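\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Con}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Que}[equation]{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\hE}{\widehat E}
\newcommand{\fm}{\mathfrak m}
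\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\mth}{\mathcal M_{\theta}}
\newcommand{\yth}{Y_{\theta}}
\newcommand{\Yo}{Y^{\circ}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\lot}{\otimes^{\mathrm L}}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sEnd}{\mathcal End}
\newcommand{\sExt}{\mathcal Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rank}{rank}

\title[The Craw--Ishii conjecture for the whole moduli space]{The Craw--Ishii conjecture for $\GL_3(\C)$ holds for the whole moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jung conjectured that for a finite group $G\subset\GL_3(\C)$, a smooth relative minimal model $Y$ of $\C^3/G$ is an irreducible component of a moduli space $\mth$ of $\theta$-stable $G$-constellations. We prove that $Y$ is isomorphic to the whole fine moduli scheme $\mth$ for a suitable generic parameter $\theta$. We also show that a singular relative minimal model is isomorphic to the whole coarse moduli space, with its reduced structure, for a suitable parameter.
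\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $G\subset\GL_3(\C)$ be a finite group. A \emph{$G$-constellation} is a $G$-equivariant coherent sheaf on $\C^3$ whose global sections form the regular representation $\C[G]$. With $R(G)$ the representation ring, put
\[
\Theta=\{\theta\in\Hom_{\Z}(R(G),\Q)\mid\theta(\C[G])=0\}.
\]
Each $\theta\in\Theta$ gives a moduli scheme $\mth$ of $\theta$-semistable $G$-constellations, which is a fine moduli space if $\theta$ is generic \cite{King}.

For $G\subset\SL_3(\C)$ and generic $\theta$, the method of Bridgeland, King and Reid \cite{BKR} shows that $\mth$ is a crepant resolution of $\C^3/G$. Every projective crepant resolution arises in this way. This is due to Craw and Ishii \cite{CI} for abelian groups and to Yamagishi \cite{Yam} in general. For subgroups of $\GL_2(\C)$, the resolutions of the form $\mth$ were determined by Ishii \cite{Ishii} and Nimura \cite{Nim}.

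For subgroups of $\GL_3(\C)$, the scheme $\mth$ can be reducible \cite{CMT}. The component containing the free orbits is called the \emph{birational component} $\yth$. Jung proposed the following.

\begin{Con}[Jung \cite{Jung}]\label{Con}
Let $G\subset\GL_3(\C)$ be finite. A smooth relative minimal model of $\C^3/G$ is isomorphic to $\mth$, or at least to $\yth$, for some $\theta$.
\end{Con}

The main theorem of \cite{Jung} gives $Y\cong\yth$ for two families of cyclic groups of type $\frac1r(1,a,b)$, with $r=abc+a+b+1$ and $r=abc+a-2b+1$ respectively. Whether $\mth$ has other components is left as a question there, even for the first family \cite[Section~4.3]{Jung}. We prove the stronger form of the conjecture for all groups, and extend it to singular minimal models.

\begin{Thm}[Main Theorem]\label{Main}
Let $G\subset\GL_3(\C)$ be any finite group and $Y\to X:=\C^3/G$ any relative minimal model. Then there exists $\theta\in\Theta$ with the following properties.
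\begin{enumerate}
\item If $Y$ is smooth, then $\theta$ is generic and the fine moduli scheme $\mth$ is isomorphic to $Y$.
\item In general, there is a morphism $\mth\to Y$ which is an isomorphism over the smooth locus of $Y$ and induces an isomorphism $(\mth)_{\mathrm{red}}\cong Y$.
\end{enumerate}
In particular, $\mth$ is irreducible.
\end{Thm}

The group may be non-abelian and may contain reflections. The proof does not use the case of $\SL_3(\C)$. It classifies all semistable sheaves of bounded length, so it also gives the following.

\begin{Cor}\label{Cor}
Suppose that $Y$ is smooth, and let $k\geq1$. For a suitable $\theta$, the stack of $\theta$-semistable equivariant sheaves with global sections $\C[G]^{\oplus k}$ is isomorphic to the stack of sheaves of length $k$ on $Y$.
\end{Cor}

\subsection{Overview of the article}
Following \cite{Jung}, a \emph{relative minimal model} is a projective birational morphism $\varphi\colon Y\to X$ such that $Y$ is $\Q$-factorial and terminal and $K_Y$ is $\varphi$-nef.

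In Section~\ref{Sec:prelim}, we define a degree for sheaves on $Y$ with proper support. In Section~\ref{Sec:balanced}, we extend the family of free orbits to a sheaf $E$ on $Y$ by maximising this degree. The construction is in the spirit of Langton's elementary modifications \cite{Lang} and the optimal extensions of Chen and Sun \cite{CS}. Over the points of codimension two in $X$, it gives the full sheaves of Esnault \cite{Esn}. The sheaf $E$ defines a fully faithful functor, which we use as a tool. Such functors were constructed by Kawamata for abelian groups \cite{Kaw1} and for a maximal terminalisation of $\C^3/G$ \cite{Kaw2}.

The main step is Proposition~\ref{Prop:semistable}. It shows that \emph{every} $\theta$-semistable object comes from $Y$, whether or not it is known to be a limit of free orbits. For this we use a tilt of the kind that Bridgeland used on surfaces \cite{Bri}. Section~\ref{Sec:main} deduces the main theorem. At the singular points of $Y$ a further argument is needed, which uses the scalar action of $\C^\times$.

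\section{$G$-constellations and relative minimal models}\label{Sec:prelim}

\subsection{Moduli spaces of $G$-constellations}
Put $V=\C^3$, $S=\C[V]$, $R=S^G$ and $\Lambda=S\rtimes G$. Let $e=|G|^{-1}\sum_{g\in G}g$, so that $S\cong\Lambda e$. The $R$-module $S$ is maximal Cohen--Macaulay. The algebra $\Lambda$ has global dimension $3$, and has the Koszul resolution by projective bimodules
\begin{equation}\label{Eq:Koszul}
\Pi_i=\Lambda\otimes_{\C[G]}(\wedge^iV^*\otimes\Lambda),\qquad 0\leq i\leq3.
\end{equation}

We identify equivariant sheaves on $V$ with left $\Lambda$-modules. A finite dimensional module $F$ is \emph{$\theta$-semistable} if $\theta(F)=0$ and $\theta(F')\geq0$ for all submodules $F'$. It is \emph{$\theta$-stable} if moreover the inequality is strict for $0\neq F'\neq F$. The parameter $\theta$ is \emph{generic} if all $\theta$-semistable $G$-constellations are $\theta$-stable.

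By King \cite{King}, the functor of flat families of $\theta$-semistable $G$-constellations is corepresented by a scheme $\mth$ of finite type. Two constellations define the same point if and only if they have the same stable factors. The stable locus is a fine moduli space. The reduced closure $\yth$ of the locus of free orbits is projective and birational over $X$ (cf.\ \cite[Section~2]{CI}).

\subsection{Relative minimal models}
From now on we fix a relative minimal model $\varphi\colon Y\to X$ and a very ample divisor $H$ on $Y$. We use the following standard facts; see \cite{KM}.

The variety $X$ is $\Q$-factorial and klt. Both $X$ and $Y$ have rational singularities. In particular $Y$ is Cohen--Macaulay, with dualising sheaf $\omega=\sO_Y(K_Y)$. Its singular locus $\Sigma$ is finite, and we put $\Yo=Y\setminus\Sigma$. By the negativity lemma and the klt condition,
\[
K_Y=\varphi^*K_X-\Xi
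\]
for an exceptional $\Q$-divisor $\Xi$ with coefficients in $[0,1)$. Let $X'\subset X$ be the largest smooth open set over which $\varphi$ is an isomorphism. Its complement has codimension at least two.

\subsection{Degrees of compact sheaves}
We call a closed subset, a divisor or a coherent sheaf on $Y$ \emph{compact} if its support is proper over $\C$. There are finitely many compact prime divisors. For a compact sheaf $Q$, write
\[
\chi(Q(kH))=\tfrac12a(Q)k^2+d(Q)k+\chi(Q),
\]
and let $[Q]$ be the $2$-cycle of $Q$. Then $a(Q)=[Q]\cdot H^2$ and $d(Q)\in\frac12\Z$.

A general hyperplane section $H'$ is a smooth surface, and
\[
d(Q)=\chi(Q|_{H'})+\tfrac12a(Q).
\]
Thus $a(Q)$ and $d(Q)$ do not change if $Q$ is altered at finitely many points. Riemann--Roch and duality on $H'$ give
\begin{equation}\label{Eq:RR}
\begin{aligned}
d(Q\otimes\sO_Y(L))&=d(Q)+L\cdot[Q]\cdot H,\\
d(\sO_D)&=-\tfrac12D\cdot(D+K_Y)\cdot H,\\
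d(\sExt^1(Q,\omega))&=-d(Q).
\end{aligned}
\end{equation}
Here $L$ is a Weil divisor, $D$ is an effective compact divisor, and in the last line $Q$ is pure of dimension two. Compact divisors cut $H'$ in curves contracted by $\varphi$. Hence the form $D^2\cdot H$ on compact divisors is negative definite \cite{Mum}.

\begin{Lem}\label{Lem:t}
There is an irrational number $t>0$ such that $d(\sO_D)>t\,a(\sO_D)$ for all effective compact divisors $D\neq0$ with integer coefficients.
\end{Lem}
\begin{proof}
Write $\Xi=\Xi'+\Xi''$, where $\Xi'$ is the part supported on $D$. The divisor $D'=D-\Xi'$ is effective and nonzero, and has no common component with $\Xi''$. Since $\varphi^*K_X$ is numerically trivial on compact divisors and $K_Y$ is nef,
\begin{align*}
D\cdot(D+K_Y)\cdot H&=D\cdot(D'-\Xi'')\cdot H\\
&\leq(D'+\Xi')\cdot D'\cdot H\\
&=D'^2\cdot H-(K_Y+\Xi'')\cdot D'\cdot H<0.
\end{align*}
So $d(\sO_D)>0$. As $d(\sO_D)$ grows quadratically in $D$ and $a(\sO_D)$ is linear, every sufficiently small $t$ works.
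\end{proof}

Fix such a $t$ and define two additive functions
\[
\deg^{\pm}Q=d(Q)\pm t\,a(Q).
\]
They are positive on sheaves of dimension one. Since $t$ is irrational, each of them vanishes precisely on the sheaves with finite support.

\section{Balanced sheaves and the diagonal}\label{Sec:balanced}

\subsection{Balanced sheaves}
For a torsion-free sheaf $P$ on $Y$, let $P_\eta$ be the constant sheaf of its rational sections. Put $P^D=\sHom(P,\omega)$.

\begin{Def}
A reflexive sheaf $P$ is \emph{$\deg^\pm$-balanced} if:
\begin{enumerate}
\item $\deg^\pm Q\geq0$ for every compact quotient $Q$ of $P$;
\item $\deg^\pm Q<0$ for every nonzero compact subsheaf $Q$ of $P_\eta/P$.
\end{enumerate}
\end{Def}

As $P$ is reflexive, the sheaves in (ii) are pure of dimension two.

\begin{Lem}\label{Lem:exist}
Let $P_0$ be reflexive. There is a unique $\deg^+$-balanced subsheaf of $(P_0)_\eta$ which agrees with $P_0$ outside a compact set.
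\end{Lem}
\begin{proof}
For two torsion-free sheaves that agree outside a compact set, put
\[
[P:P']=\deg^+\big(P/(P\cap P')\big)-\deg^+\big(P'/(P\cap P')\big).
\]
Then $[P:P'']=[P:P']+[P':P'']$. We show that $[P:P_0]$ attains a maximum.

A full flag in the generic fibre of $P_0$ induces a filtration of each $P$, with torsion-free factors $N_i(P)$ of rank one, and
\[
[P:P_0]=\sum_i[N_i(P):N_i(P_0)].
\]
Let $\sO_Y(L_i)$ be the reflexive hull of $N_i(P_0)$. The hull of $N_i(P)$ is $\sO_Y(L_i+D_i)$ for a compact divisor $D_i$. On a general hyperplane section, each of these sheaves has finite colength in its hull. If $c_i$ is the colength for $N_i(P_0)$, then \eqref{Eq:RR} gives
\begin{align*}
[N_i(P):N_i(P_0)]&\leq c_i+[\sO_Y(L_i+D_i):\sO_Y(L_i)]\\
&=c_i+\tfrac12D_i^2\cdot H+D_i\cdot(L_i-\tfrac12K_Y+tH)\cdot H.
\end{align*}
By negative definiteness, $[P:P_0]$ is bounded above, and only finitely many tuples $(D_i)$ occur with $[P:P_0]\geq0$. For a given tuple, $[P:P_0]$ lies in $\frac12\Z+t\sum D_i\cdot H^2$. So the maximum is attained at some $P$.

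Passing to the reflexive hull does not decrease $[P:P_0]$, so we may take $P$ reflexive. Maximality gives (i) and (ii); the inequality in (ii) is strict because $t$ is irrational.

If $P$ and $P'$ are both balanced, then the image of $P\to P'_\eta/P'$ is zero by (i) and (ii). Thus $P\subset P'$, and by symmetry $P=P'$.
\end{proof}

\begin{Lem}\label{Lem:dual}
If $P$ is $\deg^+$-balanced, then $P^D$ is $\deg^-$-balanced.
\end{Lem}
\begin{proof}
Let $N\subsetneq N'$ be reflexive sheaves with compact quotient. They are locally free outside a finite set, so $N^D/N'^D$ agrees with $\sExt^1(N'/N,\omega)$ outside a finite set. By \eqref{Eq:RR},
\[
\deg^-(N'/N)=-\deg^+(N^D/N'^D).
\]
Take $N'=P^D$ to obtain (i) for quotients with reflexive kernel. Take $N=P^D$ to obtain (ii) for subsheaves $N'/P^D$ with $N'$ reflexive. The other cases follow by passing to reflexive hulls, because sheaves of dimension at most one have nonnegative degree.
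\end{proof}

\begin{Lem}\label{Lem:H2}
If $P$ is balanced for either sign, then $H^2(Y,P)=0$.
\end{Lem}
\begin{proof}
Let $N/\omega$ be a nonzero compact subsheaf of $\omega_\eta/\omega$. The hull of $N$ is $\sO_Y(K_Y+D)$ for an effective compact divisor $D\neq0$. By \eqref{Eq:RR} and Lemma~\ref{Lem:t},
\[
\deg^\pm(N/\omega)\leq\deg^\pm(\sO_Y(K_Y+D)/\omega)=-d(\sO_D)\pm t\,a(\sO_D)<0.
\]
So no compact quotient $Q$ of $P$ has a nonzero map to $\omega_\eta/\omega$. By Serre duality,
\[
H^2(Q)^*=\Ext^1(Q,\omega)=\Hom(Q,\omega_\eta/\omega)=0.
\]
Apply this to $Q=P/\fm^kP$ for the maximal ideals $\fm\subset R$, and use the theorem on formal functions.
\end{proof}

\subsection{The tautological sheaf}
Regard $S$ as a sheaf on $X$. Let $E$ be the $\deg^+$-balanced sheaf which agrees with $(\varphi^*S)^{\vee\vee}$ outside a compact set. It has rank $|G|$ and equals $S$ over $X'$.

\begin{Lem}\label{Lem:full}
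Let $\fp\subset R$ be a prime of height two, and $Y_\fp=Y\times_X\Spec R_\fp$. Then $E$ and $\omega$ are globally generated on $Y_\fp$. Moreover $H^0(Y_\fp,E)=S_\fp$ and $H^1(Y_\fp,E)=0$.
\end{Lem}
\begin{proof}
The scheme $Y_\fp$ is regular, its fibres over $R_\fp$ have dimension at most one, and $H^1(Y_\fp,\sO)=0$. In this situation nef line bundles are globally generated \cite[Theorem~12.1]{Lip}, and globally generated sheaves have no $H^1$. Let $E_1\subset E|_{Y_\fp}$ be the subsheaf generated by $S_\fp$; the quotient has finite support. Since $S_\fp$ is reflexive, $H^0(E_1)=H^0(Y_\fp,E)=S_\fp$. As $H^1(E_1)=0$, the quotient has no sections, so it is zero.
\end{proof}

\begin{Lem}\label{Lem:extend}
Let $P$ be one of $\sO_Y$, $E$, $E\otimes\omega$. No nonzero element of $\Hom_{\Yo}(P,E_\eta/E)$ is annihilated by an ideal of $R$ of height at least two. Consequently, every homomorphism $P\to E$ defined over $X'$ extends to $\Yo$.
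\end{Lem}
\begin{proof}
Otherwise some element $u$ has as its annihilator a prime $\fp$ of height two or three.

Suppose that the height is two. As $P$ is globally generated on $Y_\fp$, we get a nonzero element of $H^0(Y_\fp,E_\eta/E)=S_\eta/S_\fp$ annihilated by $\fp$. This is impossible since $S_\fp$ has depth two.

Suppose that $\fp$ is maximal. The image of $u$ extends to a nonzero compact subsheaf $Q$ of $E_\eta/E$, so $\deg^+Q<0$. Outside $\Sigma$, the sheaf $Q$ is a quotient of $P$. But compact quotients of $P$ have $\deg^+\geq0$. For $P=E$ this holds by definition. For $P=E\otimes\omega$ it follows from \eqref{Eq:RR}, as $K_Y$ is nef. For $P=\sO_Y$ it follows from Lemma~\ref{Lem:t}, since a compact quotient of $\sO_Y$ is an extension of some $\sO_D$ by a sheaf of dimension at most one.

For the last assertion, apply the first to $P\to E_\eta\to E_\eta/E$.
\end{proof}

As $E$ is reflexive, sections and endomorphisms of $E$ extend from $\Yo$ to $Y$. Hence $H^0(E)=S$, and the action of $\Lambda$ on $S$ extends to $E$.

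\begin{Prop}\label{Prop:free}
The sheaf $E$ is locally free on $\Yo$. Its fibres there are $G$-constellations.
\end{Prop}
\begin{proof}
By Lemma~\ref{Lem:full}, $H^1(E)$ has finite length. Consider
\[
0\to S_\eta/S\to H^0(E_\eta/E)\to H^1(E)\to0.
\]
For a maximal ideal $\fm$ we have $\Ext^1_R(R/\fm,S_\eta/S)=\Ext^2_R(R/\fm,S)=0$. So a simple submodule of $H^1(E)$ would lift to $H^0(E_\eta/E)\subset H^0(\Yo,E_\eta/E)$, contradicting Lemma~\ref{Lem:extend}. Thus $H^1(E)=0$, and Lemma~\ref{Lem:H2} gives $\RG(E)=S$.

By Grothendieck duality, $\Ext^1_Y(E,\omega)=\Ext^1_R(S,\omega_R)=0$. By Lemmas~\ref{Lem:dual} and~\ref{Lem:H2}, $H^2(E^D)=0$. The exact sequence
\[
\Ext^1_Y(E,\omega)\to H^0(\sExt^1(E,\omega))\to H^2(E^D)
\]
shows that the finitely supported sheaf $\sExt^1(E,\omega)$ vanishes. A reflexive sheaf on a smooth threefold has projective dimension at most one, so $E$ is locally free on $\Yo$. The character of its fibres is constant, and the general fibre is a free orbit.
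\end{proof}

\subsection{A resolution of the diagonal}
Put $\sA=\sEnd(E)$. This is a reflexive sheaf of algebras with a homomorphism $\Lambda\to H^0(\sA)$. On $\Yo$ it is Morita equivalent to $\sO_Y$. The functor
\[
\Phi=\RG(Y,-)\colon D^b(\operatorname{coh}\sA)\to D^b(\operatorname{mod}\Lambda)
\]
has the left adjoint $\Psi=\sA\lot_\Lambda-$.

\begin{Prop}\label{Prop:ff}
The counit $\Psi\Phi\to\mathrm{id}$ is an isomorphism.
\end{Prop}
\begin{proof}
On $Y\times Y$, tensor the resolution \eqref{Eq:Koszul} over $\Lambda$ with the first copy of $\sA$ on the left and the second copy on the right. We obtain a complex $\sK$ in degrees $-3,\dots,0$, whose terms are summands of free $\sA\boxtimes\sA^{\mathrm{op}}$-modules of finite rank. It is the kernel of $\Psi\Phi$. The counit is induced by the multiplication $\varepsilon\colon\sK\to\Delta_*\sA$, where $\Delta$ is the diagonal. We show that $\varepsilon$ is a quasi-isomorphism.

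On $\Yo\times\Yo$, Morita equivalence turns $\varepsilon$ into a map $\varepsilon_0\colon\sK_0\to\sO_\Delta$, where
\[
\sK_0^{-i}=\big((E^\vee\boxtimes E)\otimes\wedge^iV^*\big)^G.
\]

\emph{Step 1: $\varepsilon$ is a quasi-isomorphism on $\varphi^{-1}(X')\times Y$.}
The left and right actions of $R$ on $\Pi_\bullet$ are homotopic, so $\sK$ is exact outside $Y\times_XY$. Let $\Spec R'\subset X'$ be a principal open set, and put $S'=S\otimes_RR'$. Since $S'\cong(\Lambda\otimes_RR')e$, the complex $\sK_0$ on $\Spec R'\times\Spec R'$ computes
\[
\Hom_{R'}(S',R')\lot_\Lambda S'=\Hom_{R'}(S',R')e=R'.
\]
The last identification is evaluation at $1$, which is $\varepsilon_0$.

\emph{Step 2: $\varepsilon$ splits on $W=U_1\times U_2$, where $(U_1,U_2)$ is $(\Yo,Y)$ or $(Y,\Yo)$.}
The diagonal of $\Yo$ is closed in $W$ and contained in $\Yo\times\Yo$. So it suffices to split $\varepsilon_0$. Duality for the diagonal embedding gives
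\[
\Hom(\sO_\Delta,\sK_0)=H^0\big(\Yo,\Delta^*\sK_0\otimes\omega^{-1}[-3]\big).
\]
This is the space of sections of $\Delta^*\sK_0^{-3}\otimes\omega^{-1}$ killed by the differential, and the same holds on open subsets. As $\wedge^3V^*$ has dimension one, $\Delta^*\sK_0^{-3}\otimes\omega^{-1}$ is a direct summand of $\sHom(E\otimes\omega,E)$. By Lemma~\ref{Lem:extend}, the inverse of $\varepsilon_0$ over $X'$ extends to a morphism $j\colon\sO_\Delta\to\sK_0$. The function $\varepsilon_0j$ on $\Yo$ is generically $1$, so it equals $1$.

\emph{Step 3: $\varepsilon$ is a quasi-isomorphism on $W$.}
By Step 2, $\sK|_W\cong\Delta_*\sA\oplus C$ in the derived category of bimodules. Let $R$ act through the first factor. Suppose that $C\neq0$, and let $\fp$ be a generic point of the image in $X$ of its support. By Step 1, $\fp$ has height at least two.

Put $N_i=\RG(U_i,\sA)_\fp$. The module $H^0(U_i,\sA_\eta/\sA)$ is contained in $\Hom_{\Yo}(E,E_\eta/E)$, so its localisation has no $\fp$-torsion by Lemma~\ref{Lem:extend}. Local cohomology $\RG_\fp$ kills $\RG(U_i,\sA_\eta)$. Hence
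\[
\RG_\fp N_i=\RG_\fp\big(\RG(U_i,\sA_\eta/\sA)_\fp\big)[-1]\in D^{\geq2}.
\]
By the K\"unneth formula, $\RG(W,\sK)_\fp=N_1\lot_\Lambda N_2$. As $\Lambda$ has global dimension $3$,
\[
\RG_\fp\big(N_1\lot_\Lambda N_2\big)=\RG_\fp N_1\lot_\Lambda\RG_\fp N_2\in D^{\geq1}.
\]
The complex $\RG(W,C)_\fp$ has $\fp$-power torsion cohomology. It is therefore a summand of the last complex, and lies in $D^{\geq1}$.

The terms of $\sK$ are summands of free bimodules, placed in degrees at most $0$. It follows that $\Hom(\sK|_W,C)_\fp=0$. So the identity of $C$ is killed by an element of $R\setminus\fp$, contrary to the choice of $\fp$.

\emph{Step 4.}
Let $C'\to\sK\to\Delta_*\sA$ be a distinguished triangle on $Y\times Y$. By Step 3, $C'$ is supported on the finite set $\Sigma\times\Sigma$. It lies in $D^{\leq0}$, because $\sK^0\to\Delta_*\sA$ is onto. At a point $z\in\Sigma\times\Sigma$, the terms of $\sK$ have depth at least $4$. So $\RG_z\sK\in D^{\geq1}$, and hence $C'_z=\RG_zC'\in D^{\geq1}$. Thus $C'=0$.
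\end{proof}

\section{Stability parameters}

\subsection{A tilted heart}
For a compact $\sA$-module $Q$, define
\[
\mu(Q)=\deg^-(E^D\otimes_\sA Q).
\]
The functor $E^D\otimes_\sA-$ is an equivalence on $\Yo$, and degrees ignore finite sets. So $\mu$ is additive, is positive in dimension one, and vanishes precisely on modules with finite support. We extend it additively to complexes.

Let $\sP$ be the class of compact $\sA$-modules all of whose quotients have $\mu\geq0$. Let $\sN$ be the class of those all of whose nonzero submodules have $\mu<0$. Both are closed under extensions. Since $E^D$ is $\deg^-$-balanced, for every $k$,
\begin{equation}\label{Eq:PN}
\begin{gathered}
\text{compact quotients of $\sA^{\oplus k}$ lie in $\sP$,}\\
\text{compact submodules of $(\sA_\eta/\sA)^{\oplus k}$ lie in $\sN$.}
\end{gathered}
\end{equation}

\begin{Lem}
The pair $(\sP,\sN)$ is a torsion pair in the category of compact $\sA$-modules.
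\end{Lem}
\begin{proof}
Clearly $\Hom(\sP,\sN)=0$, and each module has a largest submodule in $\sP$. It remains to show that a module $Q$ without nonzero submodules in $\sP$ lies in $\sN$. If not, choose a nonzero $Q'\subset Q$ with $\mu(Q')\geq0$ and $a(Q')$ minimal. As $Q'\notin\sP$, some quotient $Q'/Q''$ has $\mu<0$, and so has dimension two. Then $\mu(Q'')>0$ and $a(Q'')<a(Q')$, a contradiction.
\end{proof}

By \cite{HRS}, the category
\[
\sB=\{Q\mid \mathcal H^{-1}(Q)\in\sN,\ \mathcal H^0(Q)\in\sP,\ \mathcal H^i(Q)=0\text{ otherwise}\}
\]
is the heart of a bounded t-structure on complexes of $\sA$-modules with compact cohomology. For $Q\in\sB$,
\begin{equation}\label{Eq:positive}
\mu(Q)\geq0,\text{ with equality only if $Q$ is a sheaf with finite support.}
\end{equation}
For a finite dimensional $\Lambda$-module $F$, the complex $\Psi F$ has compact cohomology. Let $\Psi^iF\in\sB$ be its cohomology objects for this t-structure.

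\begin{Lem}\label{Lem:amplitude}
\leavevmode
\begin{enumerate}
\item For every finite dimensional $F$, we have $\Psi^iF=0$ for $i\neq-1,0$.
\item If $Q\in\sB$, then $\Phi Q\in D^{\geq0}$, and $\Psi F\in\sB$ for every submodule $F$ of $H^0(\Phi Q)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) Represent $\Psi F$ by a complex $P^{-3}\to\dots\to P^0$ of summands of free $\sA$-modules. The sheaf $\mathcal H^{-3}$ is both torsion and torsion-free, so it vanishes. The kernel of $P^{-2}\to P^{-1}$ is torsion-free, so $\mathcal H^{-2}$ embeds in $P^{-3}_\eta/P^{-3}$. By \eqref{Eq:PN}, $\mathcal H^{-2}\in\sN$ and $\mathcal H^0\in\sP$. This is the assertion.

(ii) By \eqref{Eq:PN}, a module in $\sN$ has no nonzero section. So $\Phi Q\in D^{\geq0}$. Put $M=H^0(\Phi Q)$ and $N=\tau_{\geq1}\Phi Q$. Proposition~\ref{Prop:ff} gives a triangle
\[
\Psi N[-1]\to\Psi M\to Q.
\]
By (i), the outer terms have no $\sB$-cohomology in negative degrees. Hence $\Psi^{-1}M=0$. By (i) again, the functor $\Psi^{-1}$ is left exact, so it vanishes on submodules of $M$.
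\end{proof}

\subsection{Classification of semistable modules}
For a finite dimensional $\Lambda$-module $F$, put
\[
\psi(F)=\mu(\Psi F),\qquad\vartheta(F)=\chi(Y,\Psi F)-\dim F.
\]
These numbers depend only on the representation of $G$ underlying $F$. Indeed, they are determined by $\dim F$ and the numbers $\chi(N\lot_\Lambda F)$ for $N=\RG(E^D(kH))$ and $N=\RG(\sA)$. Moreover, the Grothendieck group of finitely generated right $\Lambda$-modules is generated by modules induced from $\C[G]$ \cite[\S6, Theorem~7]{Qui}.

If $Q$ is an $\sA$-module with finite support, then $\Psi\Gamma(Q)=Q$. So $\psi$ and $\vartheta$ vanish on $\Gamma(Q)$. In particular they vanish on $\C[G]$.

Fix an integer $n\geq|G|$. There are finitely many representations of $G$ of dimension at most $n$. Take $m\gg0$, and choose a rational functional $\theta$ with the same sign, positive, zero or negative, as $m\psi+\vartheta$ on each of them. Then $\theta\in\Theta$, and for $\dim F\leq n$,
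\begin{equation}\label{Eq:theta}
\operatorname{sign}\theta(F)=
\begin{cases}
\operatorname{sign}\psi(F)&\text{if $\psi(F)\neq0$,}\\
\operatorname{sign}\vartheta(F)&\text{if $\psi(F)=0$.}
\end{cases}
\end{equation}

\begin{Prop}\label{Prop:semistable}
A $\Lambda$-module $F$ with $\dim F\leq n$ is $\theta$-semistable if and only if $F\cong\Gamma(Q)$ for an $\sA$-module $Q$ with finite support. In this case $Q\cong\Psi F$, and the submodules of $F$ on which $\theta$ vanishes are the $\Gamma(Q')$ for $\sA$-submodules $Q'\subset Q$.
\end{Prop}
\begin{proof}
Suppose that $F=\Gamma(Q)$, and let $F'\subset F$. By Lemma~\ref{Lem:amplitude}, $\Psi F'\in\sB$, so $\psi(F')\geq0$. If $\psi(F')=0$, then $Q'=\Psi F'$ is a sheaf with finite support by \eqref{Eq:positive}. By adjunction, the inclusion factors as
\[
F'\to\Gamma(Q')\to\Gamma(Q).
\]
Hence $\vartheta(F')=\dim\Gamma(Q')-\dim F'\geq0$. If equality holds, then $F'=\Gamma(Q')$ and $Q'\to Q$ is injective. By \eqref{Eq:theta}, $F$ is $\theta$-semistable and the last assertion holds.

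Conversely, suppose that $F$ is $\theta$-semistable. By \eqref{Eq:theta}, $\psi(F)=\vartheta(F)=0$, and $\psi\geq0$ on submodules of $F$. Put $Q=\Psi^0F$. The truncation $\Psi F\to Q$ corresponds to a map $F\to\Phi Q$, which factors through $H^0(\Phi Q)$. Let $F'$ be the kernel and $F''$ the image of $F\to H^0(\Phi Q)$.

By Lemma~\ref{Lem:amplitude}, $\Psi F''\in\sB$. Thus
\[
0\leq\psi(F'')=-\psi(F')\leq0,
\]
and $\Psi F''$ is a sheaf with finite support. As $\Psi^{-1}F''=0$, there is an exact sequence in $\sB$
\[
0\to\Psi^0F'\to Q\to\Psi F''\to0.
\]
The truncation $\Psi F\to Q$ factors through $\Psi F''$ by construction. So $Q\to\Psi F''$ has a left inverse. Therefore $\Psi^0F'=0$, and $Q\cong\Psi F''$ is a sheaf with finite support.

Now $\Psi F'=(\Psi^{-1}F')[1]$ and $\mu(\Psi^{-1}F')=-\psi(F')=0$. By \eqref{Eq:positive}, $\Psi^{-1}F'$ is a sheaf with finite support. Semistability gives
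\[
0\leq\vartheta(F')=-\dim\Gamma(\Psi^{-1}F')-\dim F'.
\]
So $F'=0$. Thus $\Psi F=Q$ and $F\subset\Gamma(Q)$. Finally, $\vartheta(F)=0$ shows that $F=\Gamma(Q)$.
\end{proof}

\section{Main theorem}\label{Sec:main}

\subsection{Families and the smooth case}
We keep the parameter $\theta$ of \eqref{Eq:theta}.

\begin{Lem}\label{Lem:families}
Let $Z$ be a scheme of finite type. Direct image along $Y\times Z\to Z$ is an equivalence between:
\begin{enumerate}
\item coherent $\sA$-modules on $Y\times Z$ which are flat over $Z$, have support finite over $Z$, and have fibres of length at most $n$ over $\sO_Y$;
\item flat families over $Z$ of $\theta$-semistable modules of dimension at most $n$.
\end{enumerate}
It commutes with base change.
\end{Lem}
\begin{proof}
Let $\sF$ be a family as in (ii). By \eqref{Eq:Koszul}, $\sA\lot_\Lambda\sF$ is a bounded complex of coherent sheaves flat over $Z$. By Proposition~\ref{Prop:semistable}, its fibres over closed points of $Z$ are sheaves in degree zero with finite support. So it is a sheaf, flat over $Z$. Its support is proper over $Z$, because $\varphi$ is proper and $R$ acts on $\sF$ through a finite $\sO_Z$-algebra. This gives a left adjoint to the direct image. The unit and counit are maps of flat families and are isomorphisms on fibres. Hence they are isomorphisms.
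\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}(i) and Corollary~\ref{Cor}]
Suppose that $Y$ is smooth. By Proposition~\ref{Prop:free}, $E\otimes-$ is an equivalence from $\sO_Y$-modules to $\sA$-modules. It sends a sheaf of length $k$ to a module whose sections form the representation $\C[G]^{\oplus k}$. So Lemma~\ref{Lem:families} with $n=k|G|$ proves the corollary.

By Proposition~\ref{Prop:semistable}, the $\theta$-semistable $G$-constellations are the fibres of $E$. They are simple $\sA$-modules, so they are $\theta$-stable. Thus $\theta$ is generic. A flat family of sheaves of length one is a line bundle on the graph of a morphism $Z\to Y$. So $Y$ represents the moduli functor, with universal family $E$.
\end{proof}

\subsection{Singular points}
For singular $Y$ we must determine the $\sA$-modules whose sections form the regular representation. We begin with the scalar action of $\C^\times$, for which linear forms have weight $1$.

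This action lifts to $Y$. Indeed, $X$ is $\Q$-factorial, so $Y=\Proj\bigoplus_k\varphi_*\sO_Y(-kD)$ for an effective exceptional divisor $D$. Its components have nonpositive discrepancy. There are finitely many such exceptional divisors over $X$ \cite[Proposition~2.36]{KM}, so $\C^\times$ fixes each of them, and the ideals $\varphi_*\sO_Y(-kD)$ are homogeneous. Hilbert polynomials are invariant under a connected group. So $E$ is equivariant by the uniqueness in Lemma~\ref{Lem:exist}.

Fix $y\in\Sigma$. It is a fixed point. Let $\hO$, $\hE$ and $\hA$ be the completions of $\sO_Y$, $E$ and $\sA$ at $y$.

\begin{Lem}\label{Lem:fixed}
The fixed locus $Y^{\C^\times}$ is analytically irreducible at $y$.
\end{Lem}
\begin{proof}
By the basepoint-free theorem, some multiple $lK_Y$ is globally generated. Its sections pull back to regular pluricanonical forms on $V$, and these have positive weights. So a homogeneous generator of $\sO_Y(lK_Y)$ at $y$ has positive weight.

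Form the index one cover $(\widetilde Y,\tilde y)\to(Y,y)$ using a homogeneous local generator. A finite cover of $\C^\times$ acts on $\widetilde Y$, and its fixed locus maps onto that of $Y$ near $y$. As $\tilde y$ is the only point over $y$, it suffices to show that the fixed locus is smooth at $\tilde y$. This is clear if $\widetilde Y$ is smooth.

Otherwise $\tilde y$ is an isolated hypersurface singularity \cite{Reid}. Write its complete local ring as $\C[[x_1,\dots,x_4]]/(g)$, where $x_i$ has weight $w_i$ and $g$ has weight $w$. The residue of $dx_1\wedge\dots\wedge dx_4/g$ generates the canonical sheaf, so $\sum w_i-w>0$. If $w\neq0$, then $g$ vanishes on the fixed linear subspace, which is therefore the fixed locus.

Suppose that $w=0$. Then $\sum w_ix_i\partial_ig=0$. The $\partial_ig$ form a regular sequence, so each $w_ix_i$ lies in the ideal they generate. Thus the Milnor algebra of $g$ is concentrated in weight zero. But the Hessian determinant of $g$ spans its socle and has weight $-2\sum w_i<0$. This is a contradiction.
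\end{proof}

\begin{Lem}\label{Lem:det}
The determinant of every direct summand of $\hE$ is torsion in $\Cl(\hO)$.
\end{Lem}
\begin{proof}
Choose an invariant affine neighbourhood $\Spec A$ of $y$ \cite{Sum}, so that $A=\bigoplus_{k\in\Z}A_k$. Let $\fm_0\subset A_0$ be the ideal of the image of $y$, let $B_0$ be the $\fm_0$-adic completion of $A_0$, and put $B=A\otimes_{A_0}B_0$. This is a graded normal domain whose completion at $y$ is $\hO$.

The group $\C^\times$ acts on the semisimple algebra $\hA/\operatorname{rad}\hA$ by inner automorphisms, so it fixes a complete set of primitive orthogonal idempotents. They lift to the degree zero part of $\Gamma(\Spec A,\sA)\otimes_AB$, since this is a finite algebra over the complete local ring $B_0$. The lifts are primitive in $\hA$. By the Krull--Schmidt theorem, every summand of $\hE$ is thus extended from a $B$-module. It suffices to show that the image of $\Cl(B)$ in $\Cl(\hO)$ is torsion.

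Call a height one prime of $B$ \emph{algebraic} if it is the only minimal prime of $\fq B$ for some height one prime $\fq$ of $A$. Algebraic primes are torsion in $\Cl(\hO)$, because $Y$ is $\Q$-factorial. We have $\dim A_0\leq2$. If $\dim A_0=0$, then $B=A$ and we are done.

Assume that $\dim A_0>0$. As $\Sigma$ is finite, $B\otimes_{B_0}\operatorname{Frac}B_0$ is a regular graded domain whose degree zero part is a field. It is a polynomial ring if the degrees have one sign, and a Laurent polynomial ring in one variable otherwise. In both cases it is factorial. So $\Cl(B)$ is generated by height one primes $\fp$ with $\fp_0:=\fp\cap B_0\neq0$.

If $\fp_0$ is maximal, then $\fp$ is algebraic, because $B/\fm_0B=A/\fm_0A$. Otherwise $\dim B_0=2$ and $\fp_0$ has height one. The height one primes of $B$ over $\fp_0$ are generic points of the fibre $\Spec(B\otimes\kappa(\fp_0))$. There are two cases.

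\emph{Case (a): the fibre is irreducible.} The ring $B_0$ has a rational singularity \cite{Bou}, so its class group is finite \cite[\S17]{Lip}. Choose $h\in B_0$ whose divisor is a positive multiple of $\fp_0$. The divisor of $h$ on $\Spec B$ is a positive multiple of $\fp$ plus a sum of primes over $\fm_0$. So $\fp$ is torsion in $\Cl(\hO)$.

\emph{Case (b): the fibre is reducible.} The degree zero part of $B\otimes\kappa(\fp_0)$ is a field. If this ring had a unit of nonzero degree, then every homogeneous element would be a unit or nilpotent, and the fibre would be irreducible. Hence $B_kB_{-k}\subset\fp_0$ for all $k\neq0$. So $\fq_0=\fp_0\cap A_0$ is a non-closed point of the fixed locus $\Spec(A_0/\sum_{k>0} A_kA_{-k})$. In particular it lies in $\Yo$.

By \cite{BB}, the fibre of $\Spec A$ over $\fq_0$ is the union of two affine spaces, the attracting and repelling sets of this fixed point. Our fibre is its base change, so both have positive dimension. Thus the fixed locus has dimension one at $\fq_0$. By Lemma~\ref{Lem:fixed}, $\fp_0$ is the only prime of $B_0$ over $\fq_0$. Affine spaces are geometrically irreducible, so $\fp$ is the only minimal prime of $(\fp\cap A)B$. Hence $\fp$ is algebraic.
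\end{proof}

Let $U$ be the punctured spectrum of $\hO$, and $G_0(U)$ its Grothendieck group of coherent sheaves.

\begin{Lem}\label{Lem:rank}
Let $\lambda\colon G_0(U)\to\Z$ be a homomorphism and $P$ a direct summand of $\hE^\vee$. Then $\lambda(P|_U)=\lambda(\sO_U)\rank P$.
\end{Lem}
\begin{proof}
By Lemma~\ref{Lem:det}, a positive multiple of $[P|_U]-(\rank P)[\sO_U]$ is a linear combination of classes of closed points of $U$. So we must show that $\lambda$ kills the class of a closed point $u$.

Choose a prime divisor of $\Spec\hO$ through $u$, and let $N$ be its normalisation. This is a complete normal surface singularity. Direct image gives a homomorphism $\Cl(N)\to G_0(U)$, whose image contains a positive multiple of $[u]$. The group $\Cl(N)$ has a divisible subgroup of finite index. Namely, the line bundles of degree zero on all exceptional curves of a resolution form a connected commutative algebraic group; see \cite{Mum} and \cite[\S14]{Lip}. Thus $\Hom(\Cl(N),\Z)=0$, and $\lambda([u])=0$.
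\end{proof}

\begin{Prop}\label{Prop:point}
Let $Q$ be an $\sA$-module with finite support such that $\Gamma(Q)$ is a $G$-constellation. Then $Q$ is supported at a single point, and this point determines the composition factors of $Q$ with their multiplicities.
\end{Prop}
\begin{proof}
Let $Q'$ be any $\sA$-module with finite support. By Proposition~\ref{Prop:ff},
\[
\Ext^i_\sA(Q',Q)=\Ext^i_\Lambda(\Gamma(Q'),\Gamma(Q)).
\]
By \eqref{Eq:Koszul}, the alternating sum of the dimensions of these spaces is
\begin{equation}\label{Eq:Euler}
\sum_i(-1)^i\dim\Hom_G(\wedge^iV^*\otimes\Gamma(Q'),\C[G])=0.
\end{equation}

Let $y\in\Sigma$. Proposition~\ref{Prop:ff} also shows that $\Ext^4$ vanishes between simple $\hA$-modules. So $\hA$ has finite global dimension, and
\[
\lambda(M)=\sum_i(-1)^i\dim\Ext^i_{\hA}(M,Q_y)
\]
is an additive function on finitely generated $\hA$-modules. By \eqref{Eq:Euler}, it vanishes on modules of finite length. So it descends to the Grothendieck group of coherent $\hA|_U$-modules, which is $G_0(U)$ by Morita equivalence. For an idempotent $\epsilon\in\hA$, the module $\hA\epsilon$ corresponds to $(\epsilon\hE)^\vee$. Lemma~\ref{Lem:rank} gives an integer $c_y$ such that
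\begin{equation}\label{Eq:mult}
\dim\epsilon Q_y=c_y\rank\epsilon\hE\quad\text{for all idempotents $\epsilon$.}
\end{equation}
The same formula holds for $y\in\Yo$, where $\sA$ is a matrix algebra.

Taking $\epsilon=1$ gives $\dim Q_y=c_y|G|$. Hence $c_y=1$ at one point, and $c_y=0$ elsewhere. For primitive $\epsilon$, the numbers \eqref{Eq:mult} are the multiplicities of the simple modules in $Q_y$.
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem~\ref{Main}(ii)]
By Lemma~\ref{Lem:families}, a family of $\theta$-semistable $G$-constellations over $Z$ corresponds to a family $Q$ of $\sA$-modules. The trivial representation occurs once in $\C[G]$. So $eQ$ is a flat family of sheaves of length one, and defines a morphism $Z\to Y$. This is functorial in $Z$, so we obtain a morphism $f\colon\mth\to Y$.

By Proposition~\ref{Prop:semistable}, the stable factors of a constellation $\Gamma(Q)$ correspond to the composition factors of $Q$. So $f$ is injective on closed points by Proposition~\ref{Prop:point}. The open subscheme $f^{-1}(\Yo)$ parametrises the modules $Q$ supported in $\Yo$. The proof of (i) shows that these are stable and that $f^{-1}(\Yo)\cong\Yo$.

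The restriction $\yth\to Y$ is a morphism over $X$, as one sees on free orbits. Hence it is proper. It is also birational and injective, and $Y$ is normal. By Zariski's main theorem, it is an isomorphism. As $f$ is injective, $\mth$ has no point outside $\yth$. Therefore $(\mth)_{\mathrm{red}}=\yth\cong Y$.
\end{proof}

\subsection{Discussions}
\subsubsection{The cyclic groups of \cite{Jung}}
For both families in \cite{Jung}, Theorem~\ref{Main} shows that the parameter can be chosen with $\mth$ smooth and irreducible. We do not claim that our parameter lies in the same chamber as Jung's. The theorem also covers the model $Z$ of the singularity $\frac1{39}(1,5,11)$, which is left open in \cite[Section~4.4]{Jung}.

\subsubsection{Singular minimal models}
In Theorem~\ref{Main}(ii) one cannot require $\theta$ to be generic. For the type $\frac12(1,1,1)$ we have $Y=X$, while every generic parameter gives the blow-up of the origin. Our argument does not determine the scheme structure of $\mth$ at the finitely many points over $\Sigma$.

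\begin{Que}
For a singular relative minimal model, can $\theta$ in Theorem~\ref{Main} be chosen so that $\mth$ is reduced?
\end{Que}

\end{document}
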